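# Integral and real Göttsche formulas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We express the integral chain complex of the Hilbert scheme of $n$ points on a complex surface as a derived functor of the chain complex of the surface. For a compact surface with a real structure the formula holds genuinely equivariantly, so it also computes the real locus. We deduce product formulas for the mod $p$ Betti numbers of the Hilbert schemes and for the mod 2 Betti numbers of their real loci, and we determine when they are maximal. This answers two questions of Totaro and, for compact real surfaces, a question of Billi, Fu, Grossi and Kharlamov.

## 1. Introduction

Let $X$ be a complex surface, not necessarily algebraic, and let $X^{[n]}$ be its Hilbert scheme (Douady space) of $n$ points.

### Previous results

Göttsche [Gö] computed the rational Betti numbers of $X^{[n]}$ for projective $X$, and de Cataldo and Migliorini [dCM] did so for analytic $X$. Markman [Ma] proved torsion-freeness results for projective Poisson surfaces. Totaro [T2] proved that $H^*(X^{[n]};\mathbb Z)$ is torsion-free for every projective $X$ with torsion-free cohomology. He also computed the mod 2 cohomology for $n=2$ in the presence of torsion [T1]. In [T2] he asks:

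1. Does the torsion-freeness theorem extend to compact, or even noncompact, complex surfaces?
2. Is the graded group $H^*(X^{[n]};\mathbb Z)$ determined by $H^*(X;\mathbb Z)$ when there is torsion?

A real structure on $X$ is an antiholomorphic involution $c$. It induces one on $X^{[n]}$. A real variety is *maximal* if it has the same total mod 2 Betti number as its real locus. Kharlamov and Răsdeaconu [KR1, KR2] studied the homology of $X^{[2]}(\mathbb R)$. Billi, Fu, Grossi and Kharlamov [BFGK] ask:

3. When is $X^{[n]}$ maximal?

Extending [Fu] and [KR1], they answer this for projective $X$ with $H^1(X;\mathbb F_2)=0$: for $n\ge2$, it is maximal exactly when $X$ is maximal and $X(\mathbb R)$ is connected. I know of no earlier general formula for the Betti numbers of $X^{[n]}(\mathbb R)$.

### New results

Section 2 defines a functor $\mathbb L\Lambda_n$ on chain complexes, derived from the degree $n$ part of the ring of symmetric functions. It also defines the complex $\mathbb S$ of reduced chains on $\mathbb C\cup\{\infty\}$, with complex conjugation.

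**Theorem A.** *For every complex surface $X$, compact or not,*
$$C_*(X^{[n]})[-2n]\simeq \mathbb L\Lambda_n\big(C_*(X)[-2]\big).$$
*In particular, $H_*(X;\mathbb Z)$ determines $H_*(X^{[n]};\mathbb Z)$. If the former has no $p$-torsion, neither does the latter. If $X$ is compact and has a real structure, there is an equivariant chain homotopy equivalence*
$$C_*(X^{[n]})\otimes\mathbb S^{-n}\simeq \mathbb L\Lambda_n\big(C_*(X)\otimes\mathbb S^{-1}\big).$$

Write $P(Y;\mathbb F_p)=\sum_i\dim H_i(Y;\mathbb F_p)\,t^i$ and $\operatorname{rk}_pA=\dim A/pA$. In the next three theorems $X$ is compact and connected.

**Theorem B.** *Put $\alpha_m=\operatorname{rk}_p\big(m\,H_1(X;\mathbb Z)\big)$. Then*
$$\sum_{n\ge0}P(X^{[n]};\mathbb F_p)\,q^n=\prod_{m\ge1}\frac{(1+t^{2m-1}q^m)^{\alpha_m}(1+t^{2m+1}q^m)^{\alpha_m}}{(1-t^{2m-2}q^m)(1-t^{2m}q^m)^{\chi(X)-2+2\alpha_m}(1-t^{2m+2}q^m)}.$$

**Theorem C.** *Let $c$ be a real structure whose real locus $F$ has $r\ge0$ components. Let $\Pi$ be the quotient of $H_1(X;\mathbb Z)$ by the classes of $c$-invariant cycles. Put*
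$$\begin{array}{lll}a_m=r-1,& e_m=\dim H_1(F;\mathbb F_2)&(m\text{ odd}),\\[2pt] a_m=\operatorname{rk}_2\big(\tfrac m2\Pi\big),& e_m=\tfrac12\big(\chi(X)-\chi(F)\big)+2a_m&(m\text{ even}).\end{array}$$
*Then*
$$\sum_{n\ge0}P\big(X^{[n]}(\mathbb R);\mathbb F_2\big)\,q^n=\prod_{m\ge1}\frac{(1+t^{m-1}q^m)^{a_m}(1+t^{m+1}q^m)^{a_m}}{(1-t^{m-1}q^m)(1-t^{m}q^m)^{e_m}(1-t^{m+1}q^m)}.$$

**Theorem D.** *Let $n\ge2$. Then $X^{[n]}$ is maximal if and only if $X$ is maximal and $c$ acts by $-1$ both on $H_2(X;\mathbb Q)$ and on the 2-primary torsion of $H_1(X;\mathbb Z)$.*

**Comparison for $n=2$.** Theorem C gives $\dim H_1(X^{[2]}(\mathbb R);\mathbb F_2)=re_1+1+a_2$. This agrees with the computation in [KR1] for maximal $X$ with $H_1(X;\mathbb F_2)=0$. Theorem B agrees with [T1, Example 2.5] for the surface with $H_1=\mathbb Z/4$.

For an Enriques surface Theorem B gives $1,1,13,13,90,13,13,1,1$, whereas that example lists $15,94,15$ in the middle. The listed numbers appear to be a slip. The exceptional divisor and its complement have total Betti numbers $32$ and $152$, and Theorem 2.1 of [T1] gives a 19-dimensional kernel for the Gysin map. The total is therefore $32+152-2\cdot19=146$, as we find.

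Theorem D and (7.2) below show that a maximal Enriques surface has maximal Hilbert square exactly when $r=2$. This corrects a remark in [KR1], which takes the complex Betti numbers from [T1].

### Method

The guiding idea is Horev's genuine equivariant factorization homology [Ho]. To reach fixed points, one refines a local-to-global invariant to a genuine equivariant one. The refinement is determined on equivariant discs, and induced discs contribute norms. One passes to geometric fixed points only at the end, where they undo the norms. Horev uses this to compute twisted topological Hochschild homology.

We apply this idea to $U\mapsto\bigoplus_nC_*(U^{[n]})$. Complexes of permutation modules take the place of genuine spectra, and the Brauer quotient takes the place of geometric fixed points. Hilbert schemes are not functorial for smooth embeddings, so we carry out the local-to-global step with constructible sheaves.

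Two further ideas are borrowed. We test sheaves by hyperbolic restriction, which Braden and Mautner [BM] used on symmetric products of the plane. Lemma 4.2 is a version of the appearance of symmetric functions along a curve, due to Grojnowski and Nakajima [Na, Ch. 9].

## 2. Permutation modules and symmetric functions

Throughout, $G$ is either trivial or $\{1,c\}$, and $c$ acts on $\mathbb C$ by conjugation. Let $\mathrm{Perm}$ be the category of finitely generated permutation $\mathbb Z[G]$-modules. These are the lattices $L$ with $H^1(G,L)=0$, and they are closed under summands, duals and tensor products.

Let $\mathcal D$ be the stable $\infty$-category of bounded complexes in $\mathrm{Perm}$. Its equivalences are the equivariant chain homotopy equivalences. It contains the cellular chains of any finite $G$-complex. The object $\mathbb S=\widetilde C_*(\mathbb C\cup\{\infty\})$ is invertible. For $|G|=2$,
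$$\mathbb S=(\mathbb Z[G]\to\mathbb Z)\ \text{ in degrees }2,1,\qquad \mathbb S^{-1}=(\mathbb Z\xrightarrow{1+c}\mathbb Z[G])\ \text{ in degrees }-1,-2.$$

For $|G|=2$ the *Brauer quotient* is $\operatorname{Br}L=L^G/(1+c)L$. Since $\operatorname{Br}\mathbb Z[I]=\mathbb F_2[I^G]$, it is symmetric monoidal, and
$$\operatorname{Br}C_*(Y)=C_*(Y^G;\mathbb F_2),\qquad \operatorname{Br}\mathbb S=\mathbb F_2[1].\tag{2.1}$$

For a lattice $L$, form the symmetric $\mathbb Q$-algebra on symbols $\psi_m(v)$ of weight $m\ge1$, linear in $v\in L$. Make it a Hopf algebra by declaring these symbols primitive. Define $h_m(v)$ by
$$\sum_m h_m(v)z^m=\exp\sum_m\psi_m(v)z^m/m,$$
and let $\Lambda(L)=\bigoplus_n\Lambda_n(L)$ be the subring generated by all $h_m(v)$.

Then $\Lambda=\Lambda(\mathbb Z)=\mathbb Z[h_1,h_2,\dots]$ is the Hopf algebra of symmetric functions, and the $\psi_m$ are the power sums. We have $\Lambda(L\oplus L')=\Lambda(L)\otimes\Lambda(L')$. Hence $\Lambda_n$ is a polynomial functor $\mathrm{Perm}\to\mathrm{Perm}$ of degree at most $n$.

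An additive functor on free abelian groups is determined by its value on $\mathbb Z$. So the self-duality of the Hopf algebra $\Lambda$ gives a natural isomorphism $\Lambda_n(L)^\vee\cong\Lambda_n(L^\vee)$.

By [BGMN, §2], a functor $T$ of degree at most $n$ from $\mathrm{Perm}$ to a stable $\infty$-category extends uniquely, and naturally in $T$, to an $n$-excisive functor $\mathbb LT$ on $\mathcal D$. The extension preserves finite geometric realizations. Since $n$-excisiveness is self-dual, it also preserves finite totalizations. Thus, for a cosimplicial simplicial object $M$ of $\mathrm{Perm}$ with bounded normalization $NM$,
$$\mathbb LT(\operatorname{Tot}NM)\simeq\operatorname{Tot}N\,T(M).\tag{2.2}$$
Every bounded complex arises this way: place its positive and negative parts along the two axes. It follows that
$$\mathbb L\Lambda(C\oplus C')\simeq\mathbb L\Lambda(C)\otimes\mathbb L\Lambda(C'),\qquad \mathbb L\Lambda_n(C)^\vee\simeq\mathbb L\Lambda_n(C^\vee).\tag{2.3}$$
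For trivial $G$ we extend $\mathbb L\Lambda_n$ to all complexes of abelian groups by filtered colimits.

## 3. Testing sheaves on equivariant discs

**Coefficients.** Let $\mathcal E=\operatorname{End}_G(\mathbb Z\oplus\mathbb Z[G])$. A $G$-module $M$ gives an $\mathcal E$-module
$$\underline M=\operatorname{Hom}_G(\mathbb Z\oplus\mathbb Z[G],M)=M^G\oplus M.$$
This identifies $\mathrm{Perm}$ with the finitely generated projective $\mathcal E$-modules. Hence $C,C'\in\mathcal D$ are equivalent as soon as $\underline C$ and $\underline{C'}$ are quasi-isomorphic. The ring $\mathcal E\otimes\mathbb Q$ is Morita equivalent to $\mathbb Q[G]$.

An equivariant sheaf $\mathcal F$ on a $G$-space $Y$ gives a sheaf $\underline{\mathcal F}$ of $\mathcal E$-modules on $Y/G$, by applying this construction to sections over invariant open sets. On complexes we apply it termwise.

**Strata.** Let $G$ act on $X$, antiholomorphically if $|G|=2$. For trivial $G$ put $F=\emptyset$. Let
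$$B=\operatorname{Sym}^n(X/G).$$
Stratify $B$ by recording the multiplicities of a cycle at points of $F$ and at the other points. A stratum with $a$ points in $F$ and $b$ other points is a manifold of dimension $2d$, where $d=a+2b$.

Let $\Delta\subset\mathbb C$ be the open unit disc. A *chart* is an equivariant holomorphic open embedding $I\times\Delta^2\to X$, where $I$ is a finite $G$-set. We use coordinates $(x,y)$ on $\Delta^2$ and put $\Sigma=I\times\Delta\times\{0\}$.

After a radial homeomorphism $\Delta\cong\mathbb C$, every component of the open set $\operatorname{Sym}^n((I\times\Delta^2)/G)\subset B$ has the form
$$U=(V_x\times V_y)/\Omega .$$
Here $V_x=V_y=\mathbb C^n$ record the coordinates of the points. The group $\Omega$ is a product of groups $S_m$ and $G\wr S_m$, and it acts real-linearly. Every point of $B$ is the origin of such a $U$. The strata are preserved by $\Omega$-invariant translations and by separate dilations of $V_x$ and $V_y$. In particular, $B$ is locally the product of a stratum and a cone.

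Call a bounded complex of sheaves of $\mathcal E$-modules on $B$ *constructible* if its cohomology sheaves are locally constant on strata. We impose no finiteness on stalks. These complexes carry the middle perverse t-structure [BBD, 2.1.13–14]. Its two halves are defined by $i_S^*K\in D^{\le-d}$ and by $i_S^!K\in D^{\ge-d}$, for all strata $S$ of dimension $2d$. For each chart put
$$\mathsf H_\Sigma(K)=R\Gamma_c\big(\operatorname{Sym}^n(\Sigma/G),K\big).$$

**Lemma 3.1.** *The functors $\mathsf H_\Sigma$ are t-exact, and together they detect nonzero constructible complexes. Consequently $K$ is perverse if all $\mathsf H_\Sigma(K)$ lie in degree 0. A map of perverse sheaves is zero, injective or invertible if all its images under the $\mathsf H_\Sigma$ are.*

*Proof.* We may forget the $\mathcal E$-action and work on one component $U$, where the functor is $R\Gamma_c(V_x/\Omega,K)$. Each of $V_x/\Omega$ and $V_y/\Omega$ meets a stratum of dimension $2d$ in a submanifold of dimension $d$. Filtering $V_x/\Omega$ by strata proves right t-exactness.

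Let $\tau:U\to V_y/\Omega$ be the projection and $i$ its zero section. We claim that $R\tau_!K\simeq i^!K$. For a vector bundle this holds whenever the cohomology sheaves of $K$ are locally constant along dilation orbits [KS, 3.7.5].

To reduce to that case, take bihomogeneous generators $f$ of the real invariant polynomials on $V_x\times V_y$. For those of degree $k>0$ in $V_x$, form the function $\operatorname{sgn}(f)|f|^{1/k}$. These functions embed $U$ as a closed subset of a trivial vector bundle over $V_y/\Omega$, compatibly with dilation of $V_x$. This proves the claim.

By base change, $R\Gamma_c(V_x/\Omega,K)\simeq(i^!K)_0$. Suppose $K\in{}^pD^{\ge0}$. The $!$-restriction of $K$ to $S\cap(V_y/\Omega)$ is locally the restriction of $i_S^!K[-d]$, so it lies in $D^{\ge0}$. Hence $i^!K\in D^{\ge0}$. This proves left t-exactness.

Finally, let $K\ne0$. Choose a point $s$ with $K_s\neq0$ in a stratum $S$ of the largest possible dimension, and centre $U$ at $s$. The other strata meeting $U$ have larger dimension, so $K|_U$ is supported on $S\cap U\cong\mathbb R^{2d}$. Then $\mathsf H_\Sigma(K)$ has the nonzero summand $R\Gamma_c(\mathbb R^d,K)\simeq K_s[-d]$. ∎

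For the standard chart in $I\times\mathbb C^2$, we may replace $\Sigma$ by $I\times\mathbb C\times\{0\}$ without changing $\mathsf H_\Sigma$. Indeed, the difference of the two symmetric products is a product with $[1,\infty)$, along which $K$ is locally constant, so its compactly supported cohomology vanishes.

## 4. The comparison

### 4.1. A topological model

Let $Z$ be a locally compact Hausdorff space. For a partition $\lambda=(\lambda_1,\dots,\lambda_\ell)$ of $n$, define
$$\sigma_\lambda:Z^\ell\to\operatorname{Sym}^nZ,\quad (z_j)\mapsto\sum\lambda_jz_j,$$
$$\psi_\lambda:L^{\otimes\ell}\to\Lambda_n(L),\quad v_1\otimes\dots\otimes v_\ell\mapsto\prod\psi_{\lambda_j}(v_j).$$
Let $\operatorname{Aut}\lambda\subset S_\ell$ be the group permuting equal parts. The sheaf
$$\bigoplus_\lambda\big(\sigma_{\lambda*}L_{\mathbb Q}^{\otimes\ell}\big)_{\operatorname{Aut}\lambda}$$
has stalk $\bigotimes_z\Lambda_{D(z)}(L)_{\mathbb Q}$ at the cycle $D=\sum D(z)z$. The identification places $\psi_{\lambda_j}(v_j)$ in the tensor factor indexed by $z_j$.

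When a point of $D$ splits, a germ spreads by the coproduct, because the $\psi_m(v)$ are primitive. The coproduct is integral. So the lattices $\bigotimes_z\Lambda_{D(z)}(L)$ are the stalks of a subsheaf $\mathcal S(L)$. This subsheaf is functorial in $L$ and compatible with restriction to subspaces of $Z$.

Let $L_\bullet$ be the reduced free abelian group on a finite $G$-simplicial model of $\mathbb C\cup\{\infty\}$, so that $NL_\bullet\simeq\mathbb S$. Take $Z=X$. Define $\mathcal M$ to be the direct image on $B$ of the bounded complex $\underline{N\mathcal S(L_\bullet)}$. It is constructible.

Write $g:\operatorname{Sym}^nX\to B$ for the projection, and let $\mathbb Q(\ell)$ be the $\ell$-th power of the sign representation. The shuffle map identifies $\mathcal M_{\mathbb Q}$, as a complex of $\mathbb Q[G]$-modules, with
$$g_*\bigoplus_\lambda\big(\sigma_{\lambda*}\mathbb Q(\ell)[2\ell]\big)_{\operatorname{Aut}\lambda}.\tag{4.1}$$

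**Lemma 4.1.** *Let $Z\subset X$ be invariant and locally closed. Suppose $Z\cong|Z_\bullet|\setminus|Z'_\bullet|$ for finite $G$-simplicial sets $Z'_\bullet\subset Z_\bullet$, and let $C^*_c(Z)$ be their relative cochain complex. Then*
$$R\Gamma_c\big(\operatorname{Sym}^n(Z/G),\mathcal M\big)\simeq\underline{\mathbb L\Lambda_n\big(\mathbb S\otimes C_c^*(Z)\big)}.$$
*Rationally, the $\lambda$-summand of (4.1) maps to the right side by the derived transformation of $\psi_\lambda$.*

*Proof.* We have $\operatorname{Sym}^n|Z_\bullet|=|\operatorname{Sym}^nZ_\bullet|$. Distinct $k$-simplices of $Z_\bullet$ take distinct values at each interior point of the standard simplex, because the diagonal is a simplicial subset of $Z_\bullet\times Z_\bullet$. Hence $\mathcal S(L)$ is constant on open cells.

Its compactly supported cohomology is therefore computed, naturally in $L$, by simplicial cochains. Put $C^k=\operatorname{Map}(Z_k\setminus Z'_k,\mathbb Z)$. The cochains of degree $k$ are
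$$\bigoplus_{D\in\operatorname{Sym}^n(Z_k\setminus Z'_k)}\ \bigotimes_z\Lambda_{D(z)}(L)=\Lambda_n(L\otimes C^k).$$
The cochains of $\sigma_{\lambda*}L^{\otimes\ell}$ are $(L\otimes C^\bullet)^{\otimes\ell}$, and they map to these by $\psi_\lambda$. The $\psi_\lambda$ are jointly surjective rationally, so the cosimplicial operators are those induced by $C^\bullet$.

On the quotient simplicial set $(\operatorname{Sym}^nZ_\bullet)/G$, the cochains of $\underline{\mathcal S(L)}$ are likewise $\underline{\Lambda_n(L\otimes C^\bullet)}$. Now put $L=L_\bullet$ and apply (2.2). ∎

For $Z=\Sigma$ we have $\mathbb S\otimes C_c^*(\Sigma)\simeq\mathbb Z[I]$. Hence
$$\mathsf H_\Sigma(\mathcal M)=\underline{\Lambda_n(\mathbb Z[I])}\quad\text{in degree }0.\tag{4.2}$$
Let $\theta_i\in H^2_c(\Sigma;\mathbb Z)$ be the positive generator on the $i$-th disc. The element $\prod\psi_{\lambda_j}(i_j)$ corresponds to the class $\theta_{i_1}\times\dots\times\theta_{i_\ell}$ in the $\lambda$-summand of (4.1). These classes have even degree, so no signs arise.

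### 4.2. The Hilbert scheme along a curve

The Hilbert–Chow map $\pi:X^{[n]}\to\operatorname{Sym}^nX$ is proper, and it is locally a product of such maps for $\mathbb C^2$ [dCM]. Define $\mathcal K$ to be the derived direct image on $B$ of $\underline{\mathbb Z_{X^{[n]}}\otimes\mathbb S^n}$. Translations in charts show that $X^{[n]}\to B$ is an equivariantly locally trivial bundle over each stratum. So $\mathcal K$ is constructible. Rationally it corresponds to $g_*R\pi_*\mathbb Q(n)[2n]$.

To compute $\mathsf H_\Sigma(\mathcal K)$ we may take $X=I\times\mathbb C^2$ and $\Sigma=\{y=0\}$. Let $Y\subset X^{[n]}$ consist of the subschemes supported on $\Sigma$.

Fix $\lambda$, a tuple $\mathbf i\in I^\ell$, and distinct numbers $x_1,\dots,x_\ell\in\mathbb C$. Let $W_{\lambda,\mathbf i}$ consist of the subschemes $Z_1\sqcup\dots\sqcup Z_\ell$ in which $Z_j$ has length $\lambda_j$ and is supported at one point of the line $\{i_j\}\times\{x=x_j\}$.

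The punctual Hilbert scheme of length $m$ is irreducible of dimension $m-1$ [Bri]. So $W_{\lambda,\mathbf i}$ is a closed irreducible subvariety of dimension $n$. It meets $Y$ in a compact set, and hence has a class $[W_{\lambda,\mathbf i}]\in H_c^{2n}(Y;\mathbb Z)$.

**Lemma 4.2.** *$\mathsf H_\Sigma(\mathcal K)$ is a finitely generated projective $\mathcal E$-module in degree 0, with underlying lattice $H^{2n}_c(Y;\mathbb Z)$. There is a group isomorphism*
$$\epsilon:H^{2n}_c(Y;\mathbb Z)\to\Lambda_n(\mathbb Z[I])\qquad\text{with}\qquad\epsilon[W_{\lambda,\mathbf i}]=\prod_j\psi_{\lambda_j}(i_j).$$

*Proof.* For one copy of $\mathbb C^2$, the set $Y$ is the attracting set of the action $(x,y)\mapsto(sx,s^{-1}y)$. Its Białynicki-Birula decomposition is a paving by affine spaces of dimension $n$, one for each partition of $n$ (see [ES] and [Na]). This paving is defined over $\mathbb R$.

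Taking products, $Y$ in general has a $G$-invariant filtration whose layers are disjoint unions of copies of $\mathbb C^n$ and $G\times\mathbb C^n$. After the twist by $\mathbb S^n$, these contribute $\underline{\mathbb Z}$ and $\underline{\mathbb Z[G]}$ in degree 0. This proves the first assertion.

For the second, the Künneth formula reduces us to one copy of $\mathbb C^2$. Let $Y'$ consist of the subschemes supported in $\{|y|\le1\}$. Scaling $y$ shows that $Y'\setminus Y$ is a product with $(0,1]$. Hence $H_c^*(Y')\cong H^*_c(Y)$.

Choose distinct $y_1,\dots,y_n\in\Delta$. For $\mathbf k\in\mathbb N^n$ with sum $n$, put $N_{\mathbf k}=\prod_j\operatorname{Hilb}^{k_j}\{y=y_j\}$. This is a closed $n$-dimensional submanifold of $X^{[n]}$ contained in $Y'$. Define
$$\epsilon(\xi)=\sum_{\mathbf k}\langle\xi,[N_{\mathbf k}]\rangle\,z_1^{k_1}\cdots z_n^{k_n}.$$

First, for a partition $\mu$ of $n$, let $E_\mu=\prod_j\operatorname{Hilb}^{\mu_j}\{x=x_j\}$. It meets $N_{\mathbf k}$ transversally, at those subsets of the grid $\{x_j\}\times\{y_j\}$ that have column sums $\mu$ and row sums $\mathbf k$. So $\epsilon[E_\mu]$ is the product of the elementary symmetric polynomials of degrees $\mu_j$.

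These products form a basis of $\Lambda_n$. That is a saturated subgroup of $\mathbb Z[z_1,\dots,z_n]$, and it has the same rank as the free group $H^{2n}_c(Y;\mathbb Z)$. Therefore $\epsilon$ is an isomorphism onto $\Lambda_n$.

Second, a point of $W_\lambda\cap N_{\mathbf k}$ is obtained by choosing, for each $j$, one of the horizontal lines to contain $Z_j$. To check transversality, put $m=\lambda_j$. Near $Z_j$ the Hilbert scheme consists of the ideals $(u(x),\,y-v(x))$, with $u$ monic of degree $m$ and $\deg v<m$. There $W_\lambda$ is given by fixing $u=(x-x_j)^m$, and $N_{\mathbf k}$ is given by fixing $v$. So the intersection is transverse, and
$$\epsilon[W_\lambda]=\prod_j\big(z_1^{\lambda_j}+\dots+z_n^{\lambda_j}\big).\qquad∎$$

### 4.3. Gluing

**Theorem 4.3.** *$\mathcal K\simeq\mathcal M$ in the derived category of sheaves of $\mathcal E$-modules on $B$.*

*Proof.* By (4.2) and Lemmas 3.1 and 4.2, both complexes are perverse and embed in their rationalizations. We construct a rational map by the usual correspondences, and then compare the integral subobjects.

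Let $\Gamma_\lambda\subset X^\ell\times_{\operatorname{Sym}^nX}X^{[n]}$ be the closure of the part lying over tuples of distinct points. It is an analytic set of pure dimension $n+\ell$. Pull back to $\Gamma_\lambda$, cap with its fundamental class, push forward to $X^{[n]}$, and apply Poincaré duality. On dualizing complexes these operations give a morphism
$$\sigma_{\lambda*}\mathbb Q[2\ell]\to R\pi_*\mathbb Q[2n].$$

This morphism is invariant under $\operatorname{Aut}\lambda$. The involution $c$ multiplies $[\Gamma_\lambda]$ by $(-1)^{n+\ell}$ and preserves the orientation of $X^{[n]}$. So the morphism commutes with $c$ after twisting its source by $(\ell)$ and its target by $(n)$. Since $\mathbb Q[G]$ is semisimple, (4.1) now gives a map $\gamma:\mathcal M_{\mathbb Q}\to\mathcal K_{\mathbb Q}$. It is compatible with equivariant holomorphic open embeddings.

We compute $\mathsf H_\Sigma(\gamma)$ in $I\times\mathbb C^2$. The class $\theta_{i_1}\times\dots\times\theta_{i_\ell}$ is the restriction of the Thom class of the product of the lines $\{i_j\}\times\{x=x_j\}$. Near this product the projection $\Gamma_\lambda\to X^\ell$ is a locally trivial bundle, and the preimage of the product maps isomorphically onto $W_{\lambda,\mathbf i}$. Hence $\mathsf H_\Sigma(\gamma)$ sends $\prod\psi_{\lambda_j}(i_j)$ to $[W_{\lambda,\mathbf i}]$.

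So $\mathsf H_\Sigma(\gamma)=\epsilon_{\mathbb Q}^{-1}$ on underlying vector spaces, and it identifies the two lattices. Both $\mathsf H_\Sigma(\mathcal M)$ and $\mathsf H_\Sigma(\mathcal K)$ have the form $\underline L$, so it identifies these $\mathcal E$-modules too.

By Lemma 3.1 the composite $\mathcal M\to\mathcal K_{\mathbb Q}/\mathcal K$ is zero, and the resulting map $\mathcal M\to\mathcal K$ is an isomorphism. ∎

**The equivalences in Theorem A.** For compact $X$, triangulate $X$ and $X^{[n]}$ equivariantly. Theorem 4.3 and Lemma 4.1 give
$$\mathbb S^n\otimes C^*(X^{[n]})\simeq\mathbb L\Lambda_n\big(\mathbb S\otimes C^*(X)\big)\quad\text{in }\mathcal D.$$
Dualizing by (2.3) gives the equivariant statement.

For trivial $G$ and arbitrary $X$, exhaust a triangulation of $X$ by finite unions of open stars. The cochain description in Lemma 4.1 is compatible with extension by zero. The colimit gives $C_c^*(X^{[n]})[2n]\simeq\mathbb L\Lambda_n(C^*_c(X)[2])$, and Poincaré duality gives the stated form.

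A complex of abelian groups is determined up to quasi-isomorphism by its homology, so $H_*(X;\mathbb Z)$ determines $H_*(X^{[n]};\mathbb Z)$. The assertion about torsion is proved in §6.1.

## 5. Computing the derived functor

Let $\mathcal H$ be the abelian category of connected, weight-graded, commutative and cocommutative Hopf algebras of finite type over $\mathbb F_p$, with no sign rule. Its direct sum is the tensor product. For $A\in\mathcal H$, define integers $g_m(A)$ by writing its Hilbert series as $\prod_m(1-q^m)^{-g_m(A)}$. We use three classical facts.

* **(H1)** For a short exact sequence $A'\to A\to A''$, there is an isomorphism $A\cong A'\otimes A''$ of left $A'$-modules and right $A''$-comodules [MM, 4.4]. In particular the $g_m$ are additive.
* **(H2)** A reduced object of $\mathcal H$ is a polynomial algebra [MM, 7.11].
* **(H3)** Graded Dieudonné theory [Sch] gives exact functors $D_m$ from $\mathcal H$ to finite abelian $p$-groups, where $D_m$ depends only on weights at most $m$. On $\mathbb F_p[x]/(x^p)$ with $x$ of weight $k$, the functor $D_m$ is $\mathbb Z/p$ for $m=k$ and zero otherwise.

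In any bounded range of weights, every object is an iterated extension of these truncated polynomial algebras. Hence
$$g_m(A)=\operatorname{length}D_mA-\operatorname{length}D_{m/p}A,\tag{5.1}$$
where the last term is zero if $p\nmid m$.

We need two additive functors to $\mathcal H$:
$$T_p(L)=\Lambda(L)/p\quad(G\text{ trivial}),\qquad T_{\mathbb R}(L)=\operatorname{Br}\Lambda(L)\quad(|G|=p=2).$$
We have $T_{\mathbb R}(\mathbb Z)=\Lambda/2$. The module $\Lambda(\mathbb Z[G])=\Lambda\otimes\Lambda$ is the norm of $\Lambda$. The map $f\mapsto f\otimes f$ identifies $T_{\mathbb R}(\mathbb Z[G])$ with $\Lambda/2$, with weights doubled, and $c$ acts trivially on it. Consequently
$$T_{\mathbb R}(L)\cong T_2(L^G)\text{ with weights doubled, naturally in free }\mathbb Z[G]\text{-modules }L.\tag{5.2}$$
All values of $T_p$ and $T_{\mathbb R}$, and their graded duals, are polynomial algebras. Also, $g_m(T_{\mathbb R}L)$ equals $\dim\operatorname{Br}L$ for odd $m$ and $\operatorname{rank}L^G$ for even $m$.

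**Lemma 5.1.** *Let $p^k$ be the largest power of $p$ dividing $m$. There are natural isomorphisms*
$$D_mT_p(L)\cong L/p^{k+1}L,\qquad D_mT_{\mathbb R}(L)\cong L^G/2^k(1+c)L.$$

*Proof.* By (5.1), $D_m(\Lambda/p)$ has length $k+1$. Multiplication by $p$ in $\mathcal H$ sends $\sum h_jz^j$ to $\sum h_j^pz^{pj}$. Its cokernel is $\mathbb F_p[h_1,h_2,\dots]/(h_j^p)$, on which $D_m$ has length one. So $D_m(\Lambda/p)$ is cyclic, which gives the first formula.

A generator of $D_mT_{\mathbb R}(\mathbb Z)\cong\mathbb Z/2^{k+1}$ defines a natural map
$$L^G=\operatorname{Hom}_G(\mathbb Z,L)\to D_mT_{\mathbb R}(L).$$
The map $1+c:\mathbb Z\to\mathbb Z[G]$ induces $h_{2j}\mapsto h_j\otimes h_j$ on $T_{\mathbb R}$, so it induces a surjection. Thus our natural map is also onto for $L=\mathbb Z[G]$, where its target has length $k$. For both $L=\mathbb Z$ and $L=\mathbb Z[G]$, the kernel is therefore $2^k(1+c)L$. ∎

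For $T=T_p$ or $T_{\mathbb R}$, put $\mathcal P_T(C)=\sum_{i,n}\dim H_i(\mathbb LT(C)_n)\,t^iq^n$, where $n$ is the weight. By (2.3), $\mathcal P_T$ turns direct sums into products.

**Lemma 5.2.** *Let $C=(C_1\to C_0\to C_{-1})$ and $A_i=T(C_i)$. Put*
$$K=\ker(A_1\to A_0),\quad J=\operatorname{coker}(A_0\to A_{-1}),\quad\kappa_m=\sum_i(-1)^ig_m(A_i).$$
*Then*
$$\mathcal P_T(C)=\prod_m\frac{(1+tq^m)^{g_m(K)}(1+t^{-1}q^m)^{g_m(J)}}{(1-q^m)^{\kappa_m+g_m(K)+g_m(J)}}.$$

*Proof.* By (2.2), $\mathbb LT(C)$ is the bar–cobar double complex with terms $A_1^{\otimes i}\otimes A_0\otimes A_{-1}^{\otimes j}$. Let $A'\subset A_0$ be the image of $A_1$, with Hopf quotient $A''$. The coaction of $A_{-1}$ factors through $A''$. By (H1), the double complex is the tensor product of the bar complex of the $A_1$-module $A'$ and the cobar complex of the $A_{-1}$-comodule $A''$.

Since $A_1$ is free over $K$, the first factor has homology $\operatorname{Tor}^K(\mathbb F_p,\mathbb F_p)$. By (H2), $K$ is polynomial, so this has series $\prod(1+tq^m)^{g_m(K)}$.

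Let $H$ be the middle homology of $A_\bullet$ in $\mathcal H$, and let $A'''\subset A_{-1}$ be the image of $A_0$. By (H1), $A''\cong H\otimes A'''$ as a comodule. The dual of the preceding argument shows that the second factor has homology $H\otimes\operatorname{Cotor}^J(\mathbb F_p,\mathbb F_p)$. The graded dual of $J$ is polynomial by (H2), so this Cotor has series $\prod(1+t^{-1}q^m)^{g_m(J)}$.

Finally, additivity gives $g_m(H)=\kappa_m+g_m(K)+g_m(J)$. ∎

For $T=T_p$, Lemma 5.1 gives $D_mJ=H_{-1}(C)/p^{k+1}$. So (5.1) and duality yield
$$g_m(J)=\operatorname{rk}_p\big(mH_{-1}(C)\big),\quad g_m(K)=\operatorname{rk}_p\big(mH_{-1}(C^\vee)\big),\quad\kappa_m=\chi(C).\tag{5.3}$$

## 6. The product formulas

Theorem A and (2.1) give
$$\begin{aligned}\sum_nP(X^{[n]};\mathbb F_p)\,t^{-2n}q^n&=\mathcal P_{T_p}\big(C_*(X)[-2]\big),\\ \sum_nP(X^{[n]}(\mathbb R);\mathbb F_2)\,t^{-n}q^n&=\mathcal P_{T_{\mathbb R}}\big(C_*(X)\otimes\mathbb S^{-1}\big).\end{aligned}\tag{6.1}$$

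We read off the contribution of the top and bottom cells from $\mathbb P^2$. By [ES], the schemes $(\mathbb P^2)^{[n]}$ have affine pavings defined over $\mathbb R$. Counting cells by $z^{\dim}q^n$ gives
$$\prod_m\big[(1-z^{m-1}q^m)(1-z^mq^m)(1-z^{m+1}q^m)\big]^{-1}.$$
Closures of cells carry fundamental classes, integrally on complex points and mod 2 on real points [BH]. So the complex homology is free, and the substitutions $z=t^2$ and $z=t$ give the complex and real Poincaré series.

We have $C_*(\mathbb P^2)\otimes\mathbb S^{-1}\simeq\mathbb S^{-1}\oplus\mathbb Z\oplus\mathbb S$. For $|G|=2$ this is a case of (6.3) below, since the complement of a ball in $\mathbb P^2$ retracts onto a line. Dividing by the contribution $\prod(1-q^m)^{-1}$ of $\mathbb Z$, we get
$$\begin{aligned}\mathcal P_{T_p}(\mathbb Z[-2]\oplus\mathbb Z[2])&=\prod_m\big[(1-t^{-2}q^m)(1-t^2q^m)\big]^{-1},\\ \mathcal P_{T_{\mathbb R}}(\mathbb S^{-1}\oplus\mathbb S)&=\prod_m\big[(1-t^{-1}q^m)(1-tq^m)\big]^{-1}.\end{aligned}\tag{6.2}$$

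### 6.1. Theorem B and the torsion assertion

For compact connected $X$ we have $C_*(X)[-2]\simeq\mathbb Z[-2]\oplus C\oplus\mathbb Z[2]$, with $C$ in degrees $1,0,-1$. Here $\chi(C)=\chi(X)-2$, and Poincaré duality gives $H_{-1}(C)\cong H_{-1}(C^\vee)\cong H_1(X;\mathbb Z)$. Theorem B follows from Lemma 5.2, (5.3), (6.1) and (6.2).

Now let $X$ be any surface whose homology has no $p$-torsion. The groups $H_0$, $H_3$ and $H_4$ of $X$ are torsion-free. Pass to finitely generated subgroups of the homology. This writes $C_*(X)[-2]$ as a filtered colimit of finite sums of copies of $\mathbb Z[\pm2]$ and a complex $C$ in degrees $1,0,-1$ with no $p$-torsion in its homology.

The homology of $\mathbb L\Lambda(\mathbb Z[\pm2])$ is free, because it is a summand of the answer for $\mathbb P^2$. By Lemma 5.2 and (5.3), $\mathbb L\Lambda_n(C)$ has the same Betti numbers at $p$ as at all large primes, so its homology has no $p$-torsion. The Künneth formula and passage to the colimit complete the proof of Theorem A. ∎

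### 6.2. Theorem C when $F\ne\emptyset$

Let $X^\circ$ be the complement of a small invariant open ball around a real point. Put $C=\widetilde C_*(X^\circ)\otimes\mathbb S^{-1}$. We claim that
$$C_*(X)\otimes\mathbb S^{-1}\simeq\mathbb S^{-1}\oplus C\oplus\mathbb S.\tag{6.3}$$
A real base point splits off the first summand. For the last, we need a section of the collapse map
$$C_*(X)\to\mathbb S^2\simeq\big(\mathbb Z[G]\xrightarrow{1-c}\mathbb Z[G]\to\mathbb Z\big),$$
whose target lies in degrees $4,3,2$.

The involution preserves orientation and permutes the 4-cells freely, so $[X]=u+cu$ for some chain $u$. Then $\partial u$ is anti-invariant, so $\partial u=v-cv$ for some $v$, and $\partial v$ is invariant. The triple $(u,v,\partial v)$ defines a map $\mathbb S^2\to C_*(X)$. Its composite with the collapse has degree one. Since $\mathbb S^2$ is invertible, its endomorphism ring is $\mathbb Z$, so the composite is the identity. This proves (6.3).

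**Reduction to three terms.** The terms of $C$ outside degrees $1,0,-1$ lie in degrees $3,2,-2$, and they are free over $\mathbb Z[G]$. The homology of $C$ vanishes in those degrees, and $H_1(C)\cong H_3(X;\mathbb Z)$ is torsion-free. Surjections onto projective $\mathbb Z[G]$-modules split. So do injections from them into lattices with torsion-free cokernel. We can therefore cancel these three terms and apply Lemma 5.2.

**The numbers $\kappa_m$.** For odd $m$ we have $\kappa_m=\chi(\operatorname{Br}C)=2-\chi(F)$. For even $m$,
$$\kappa_m=\chi(C^G)=\tfrac12\big(\chi(C)+\chi(\operatorname{Br}C)\big)=\tfrac12\big(\chi(X)-\chi(F)\big).$$

**The numbers $g_m(J)$.** For any $E\in\mathcal D$, the explicit form of $\mathbb S^{-1}$ gives a quasi-isomorphism
$$(E\otimes\mathbb S^{-1})^G\simeq(E/E^G)[-2].\tag{6.4}$$
On homology, the transfer $1+c$ corresponds to the map induced by $E\to E/E^G$. Take $E=\widetilde C_*(X^\circ)$, and note that the summand $\mathbb S$ in (6.3) contributes nothing in degree $-1$. The image of the transfer in $\Pi'=H_{-1}(C^G)$ is then the group $\Pi$ of Theorem C. The quotient is
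$$\Pi'/\Pi=H_{-1}(\operatorname{Br}C)=\widetilde H_0(F;\mathbb F_2).$$

By Lemma 5.1, $D_mJ=\Pi'/2^k\Pi$. This group has length $r-1+\operatorname{length}(\Pi/2^k\Pi)$. Now (5.1) gives $g_m(J)=a_m$.

**The numbers $g_m(K)$.** Each $X^{[n]}(\mathbb R)$ is a closed manifold of dimension $2n$. So the second series in (6.1) is invariant under $t\mapsto t^{-1}$. By (6.2) and Lemma 5.2, this says
$$\prod_m\left(\frac{1+tq^m}{1+t^{-1}q^m}\right)^{g_m(K)-g_m(J)}=1.$$
Induction on $m$ gives $g_m(K)=g_m(J)$. Since $e_m=\kappa_m+2a_m$, multiplying the contributions in (6.3) and replacing $q$ by $tq$ proves the formula.

### 6.3. Theorem C when $F=\emptyset$

Now $C_*(X)\otimes\mathbb S^{-1}$ is a complex of free $\mathbb Z[G]$-modules. By (5.2) and (6.4), we must apply $\mathbb LT_2$ to $C_*(X/G;\mathbb Z^-)[-2]$ and double the weights. Here $\mathbb Z^-$ is the sign local system of the double cover.

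The manifold $X/G$ is orientable. Its twisted homology has $H_0=\mathbb Z/2$ and $H_1=\Pi$, by the long exact sequence for $C_*(X)^G\subset C_*(X)$. Duality gives $H_4=0$ and $\operatorname{Tors}H_3=\mathbb Z/2$. Let $E=(\mathbb Z\xrightarrow2\mathbb Z)$ in degrees $1,0$. Then
$$C_*(X/G;\mathbb Z^-)[-2]\simeq E[1]^\vee\oplus C\oplus E[1],$$
with $C$ in degrees $1,0,-1$, $H_{-1}(C)=\Pi$ and $\chi(C)=\chi(X)/2$.

The simplicial algebra $\mathbb LT_2(E)$ is the bar construction of the endomorphism of $\Lambda/2$ that sends $h_{2j}$ to $h_j^2$ and kills the odd $h_j$. It is equivalent to a tensor product of two kinds of factors:

* the algebras $\mathbb F_2[h_j]/(h_j^2)$, for all $j$;
* the bar constructions of $\mathbb F_2[h_j]$, for odd $j$.

Each factor has homology an exterior algebra on one class of weight $j$, in degree 0 or 1 respectively. A further bar construction computes $\mathbb LT_2(E[1])$. For each factor its spectral sequence has at most one class in each weight, so it collapses. Thus
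$$\mathcal P_{T_2}(E[1])=\prod_j(1-tq^j)^{-1}\prod_{j\text{ odd}}(1-t^2q^j)^{-1}.$$
The series for $E[1]^\vee$ is obtained by $t\mapsto t^{-1}$.

Apply Lemma 5.2 and (5.3) to $C$, where $g_j(K)=g_j(J)$ by symmetry as before. Doubling the weights gives exactly the factors of Theorem C with $m=2j$, before the substitution $q\mapsto tq$, together with
$$\prod_{m\text{ odd}}\big[(1-t^2q^{2m})(1-t^{-2}q^{2m})\big]^{-1}.$$
These are the factors with $m$ odd, because $a_m=-1$ and $e_m=0$. ∎

## 7. Proof of Theorem D

By the Smith exact sequence, a finite $G$-complex is maximal if and only if every mod 2 homology class is represented by an invariant cycle.

**Step 1: if $X^{[n]}$ is maximal, so is $X$.** Adding the components of a simplex gives an equivariant chain map $C_*(\operatorname{Sym}^nX)\to C_*(X)$. The composite $H_i(X^{[n]};\mathbb F_2)\to H_i(X;\mathbb F_2)$ is onto for $1\le i\le3$: add $n-1$ fixed distinct points disjoint from a given cycle. So all classes of $X$ in these degrees have invariant representatives. If $F\neq\emptyset$, the same holds in degrees 0 and 4, and $X$ is maximal.

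If $F=\emptyset$, invariant cycles are transfers from $X/G$, and any two have even intersection number. Poincaré duality then makes $X$ a mod 2 homology sphere. This contradicts $c_1^2=2\chi+3\operatorname{sign}=4$.

From now on $X$ is maximal. Put $s_i=\dim H_i(X;\mathbb Q)^G$, and let $\Theta$ be the image under $1+c$ of the 2-primary torsion of $H_1(X;\mathbb Z)$. Write $b_*$ for the total mod 2 Betti number. We shall prove
$$\frac{\sum_nb_*(X^{[n]})\,q^n}{\sum_nb_*(X^{[n]}(\mathbb R))\,q^n}=\prod_{j\ge1}\left(\frac{1+q^{2j}}{1-q^{2j}}\right)^{s_2+2\operatorname{rk}_2(j\Theta)}.\tag{7.1}$$

This implies Theorem D. If $s_2=0$ and $\Theta=0$, the product is 1. Otherwise it has nonnegative coefficients and a positive coefficient of $q^2$. The denominator on the left has positive coefficients, so in that case $X^{[n]}$ is not maximal for any $n\ge2$.

**Step 2: the ratio.** Take $p=2$ and $t=1$. Put $d_m=\alpha_m-a_m$ and $\omega_m=(1+q^m)/(1-q^m)$. Maximality of $X$ reads $\chi(X)+4\alpha_1=4r-\chi(F)$, or equivalently $\chi(X)+\chi(F)-4=-4d_1$.

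So the ratio of the $m$-th factors in Theorems B and C is $\omega_m^{2d_1}(1-q^m)^{4d_1}$ for odd $m$, and $\omega_m^{2d_m}(1-q^m)^{2d_1}$ for even $m$. We also have
$$\prod_m\omega_m=\prod_{m\text{ odd}}(1-q^m)^{-2}\prod_{m\text{ even}}(1-q^m)^{-1}.$$
Hence the left side of (7.1) equals $\prod_j\omega_{2j}^{2(d_{2j}-d_1)}$.

**Step 3: the number $d_1$.** Let $b_1=\dim H_1(X;\mathbb Q)$ and $\tau=\operatorname{rk}_2\operatorname{Tors}H_1(X;\mathbb Z)$. Add the Lefschetz formula for $\chi(F)$ to the equality $b_*(F)=b_*(X)$. Since $\chi(F)+b_*(F)=4r$, this gives
$$r=1+(b_1-s_1)+\tau+s_2/2.\tag{7.2}$$
As $\alpha_1=b_1+\tau$, we obtain $d_1=s_1-s_2/2$.

**Step 4: the numbers $d_{2j}$.** Let $H=H_1(X;\mathbb Z_{(2)})$, and let $H^\pm\subset H$ be generated by the classes of cycles $z$ with $cz=\pm z$. Then $\Pi_{(2)}=H/H^+$.

First, $H=H^++H^-$. An invariant mod 2 cycle of degree 1 is the sum of a mod 2 cycle in $C_*(F)$ and one in $(1-c)C_*(X)$. Both complexes have torsion-free $H_0$; for the second it is zero, because $X$ is connected and $F\ne\emptyset$. So both cycles lift integrally, and Nakayama's lemma applies.

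Second, the subgroup $H[2]$ killed by 2 lies in $H^+$. Each of its elements is the Bockstein of a mod 2 class of degree 2. That class has an invariant representative, which lifts to an invariant integral chain $z$. Then $\partial z/2$ is an invariant cycle.

It follows that $H^+\cap H^-=H^-[2]$, and hence
$$\Pi_{(2)}\cong2H^-,\qquad 2H=2H^+\oplus2H^-.$$
The module $2H^+=(1+c)H$ has rank $s_1$ and torsion subgroup $\Theta$. Therefore
$$d_{2j}=\operatorname{rk}_2(2jH)-\operatorname{rk}_2(j\Pi)=s_1+\operatorname{rk}_2(j\Theta).$$
Together with Steps 2 and 3, this proves (7.1) and Theorem D. ∎
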